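\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}

\begin{document}

\title[Symmetry for nonlocal equations up to dimension eight]
{One-dimensional symmetry for nonlocal semilinear equations up to dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study monotone entire solutions of $\cL u=f(u)$, where $\cL$ is an integral operator whose kernel is even, nonnegative and has finite second moment. In $\R^3$ we prove that bounded monotone solutions with bounded gradient are one-dimensional, for every such kernel and every $f\in C^1$. For solutions joining the two wells of a double-well potential, we prove the same up to dimension $8$ for all radial kernels, and this dimension is optimal. We also treat all compactly supported kernels in $\R^4$. No Harnack inequality, scaling property or regularity of the kernel is required.
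\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the equation
\begin{equation}\label{EQ}
\cL u=f(u)\quad\text{in }\R^n,\qquad
\cL u(x):={\rm P.V.}\int_{\R^n}\big(u(x)-u(y)\big)K(x-y)\,dy .
\end{equation}
Our standing assumption is that $K$ is measurable and
\begin{equation}\label{K}
K\ge0,\qquad K(z)=K(-z),\qquad 0<\int_{\R^n}|z|^2K(z)\,dz<\infty .
\end{equation}
Both convolution operators and truncated fractional Laplacians are allowed. Solutions are bounded continuous functions satisfying \eqref{EQ} in the sense of distributions. A solution is \emph{stable} if $\int\xi\,\cL\xi\ge\int f'(u)\xi^2$ for all $\xi\in C_c^\infty(\R^n)$. It is \emph{one-dimensional} if it depends only on $x\cdot e$ for some unit vector $e$.

De Giorgi conjectured that bounded solutions of $-\Delta u=u-u^3$ such that
\begin{equation}\label{mono}
u\in C^1(\R^n),\qquad \partial_{x_n}u>0\quad\text{in }\R^n
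\end{equation}
are one-dimensional if $n\le8$. This was proved for $n=2$ in \cite{GG} and for $n=3$ in \cite{AC,AAC}. Savin \cite{S1} (see also \cite{W}) proved it for $n\le8$ under the condition
\begin{equation}\label{LIM}
\lim_{x_n\to\pm\infty}u(x',x_n)=\pm1\qquad\text{for all }x'\in\R^{n-1},
\end{equation}
and counterexamples exist for $n\ge9$ \cite{DKW}. Recent preprints remove \eqref{LIM} for $n=4$ \cite{CFFFS,L1} and for $n\le8$ \cite{OAI}. For the fractional Laplacian and other homogeneous kernels, results beyond the plane can be found in \cite{CC,DFV,DSV,FiS,S2}. They rely on scaling or on an extension problem, and those kernels do not satisfy \eqref{K}.

For short range kernels, Hamel, Ros-Oton, Sire and Valdinoci \cite{HRSV} proved the symmetry of monotone solutions when $n=2$, $K$ has compact support and $\cL$ satisfies a Harnack inequality. They left the case $n\ge3$ open. Further planar results are due to Fazly and Gui \cite{FG} and Fazly and Sire \cite{FS}. We know of no earlier result of this type for the operators of \cite{HRSV} in dimension $n\geq3$.

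Our first theorem settles dimension three.

\begin{thm}\label{T1}
Assume \eqref{K}, let $f\in C^1(\R)$, and let $u$ be a bounded Lipschitz solution of \eqref{EQ}. Suppose that either $n\le3$ and \eqref{mono} holds, or $n=2$ and $u$ is stable. Then $u$ is one-dimensional.
\end{thm}

In higher dimensions we take $f=-W'$, where
\begin{equation}\label{W}
W\in C^2([-1,1]),\quad W>0\text{ in }(-1,1),\quad W(\pm1)=W'(\pm1)=0,\quad W''(\pm1)>0 .
\end{equation}

\begin{thm}\label{T2}
Assume \eqref{K} and \eqref{W}. Let $u$ be a solution of $\cL u=-W'(u)$ satisfying \eqref{mono} and \eqref{LIM}. Then $u$ is one-dimensional in each of the following cases:
\begin{itemize}
\item[(a)] $n\le8$ and $K$ is radial;
\item[(b)] $n=4$, $K$ has compact support and $W\in C^\infty([-1,1])$.
\end{itemize}
For every $n\ge9$, the conclusion fails for some radial $K$ and smooth $W$ satisfying \eqref{K} and \eqref{W}.
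\end{thm}

The main ingredient is a rigidity result which holds in every dimension and for every kernel.

\begin{thm}\label{T3}
Let $n\ge3$, assume \eqref{K} and \eqref{W}, and let $u$ be a solution of $\cL u=-W'(u)$ satisfying \eqref{mono} and \eqref{LIM}. Suppose that there are $R_j\to\infty$, a unit vector $e$ and $t_0\in[-\infty,\infty]$ such that
\begin{equation}\label{flat}
u(R_jx)\to\operatorname{sign}(x\cdot e-t_0)\quad\text{in }L^1_{\rm loc}(\R^n).
\end{equation}
Then $u$ is one-dimensional.
\end{thm}

\begin{rema}
Some growth restriction is needed in Theorem~\ref{T1}: if $K$ is radial and compactly supported, then $e^{x_2}\cosh x_1$ solves \eqref{EQ} with a linear $f$. (The proof in \cite{HRSV} uses the boundedness of $\partial_{x_1}u$ and $f'(u)$.) By Section~\ref{RED}, the Lipschitz bound is automatic when $\sup f'(u)<\int K$, and in particular for all non-integrable kernels.
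\end{rema}

\begin{rema}
Part (b) of Theorem~\ref{T2} uses an anisotropic Bernstein theorem from the preprint \cite{CLL}, stated in Section~\ref{PF2}. Nothing else depends on it. We do not know whether \eqref{LIM} can be removed from Theorem~\ref{T2}. Nor do we know whether non-radial kernels give counterexamples in $\R^5$, as local anisotropic equations do \cite{LWWW}. The kernel in our example for $n\ge9$ decays exponentially, but is not compactly supported.
\end{rema}

Several ideas below come from earlier work. Testing stability with $|\nabla u|$ goes back to \cite{SZ}, and to \cite{FG,FS} for integral operators; the planar part of Theorem~\ref{T1} is a variant of these arguments. Energy bounds and minimality are obtained by sliding, as in \cite{AC,AAC}, through an identity akin to the nonlocal calibration of \cite{CEF}. Theorem~\ref{T3} is proved by a De Giorgi iteration on the tilt of the gradient, in place of the improvement of flatness of \cite{S1,W}. This is inspired by Bellettini's work on stable minimal hypersurfaces \cite{B}. A superlinear estimate for the region of large tilt also appears, for the local equation, in \cite{L2}.

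In Section~\ref{RED} we reduce \eqref{EQ} to an equation with an integrable kernel. Sections~\ref{PF1}, \ref{PF3} and~\ref{PF2} contain the proofs of Theorems~\ref{T1}, \ref{T3} and~\ref{T2}, respectively.

\section{Reduction to a convolution equation}\label{RED}

We call $J$ \emph{admissible} if it is an even probability density with finite second moment which is bounded below by a positive constant on each ball. We shall work with the equation
\begin{equation}\label{CONV}
J*u=g(u)\quad\text{in }\R^n .
\end{equation}
A solution of \eqref{CONV} is called stable if
\begin{equation}\label{STAB}
\int\xi\,(J*\xi)\le\int g'(u)\,\xi^2\qquad\text{for all }\xi\in L^2(\R^n).
\end{equation}
The passage from \eqref{EQ} to \eqref{CONV} uses the resolvent of $\cL$, as in the Birman--Schwinger principle.

\begin{lem}\label{Lred}
Let $u$ be a nonconstant solution of \eqref{EQ}, let $I$ be the closure of its range, and let $\lambda>\max_I|f'|$. Set $\kappa:=\int K\in(0,\infty]$, $\beta:=\lambda/(\lambda+\kappa)\in[0,1)$ and
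\[
h(t):=t+\frac{f(t)}{\lambda},\qquad g(h(t)):=\frac{t-\beta h(t)}{1-\beta}\qquad(t\in I).
\]
Then $v:=h(u)$ solves $J*v=g(v)$ for an admissible $J$, and $v$ is stable if $u$ is. If $K$ is radial, so is $J$. If $K$ has compact support, all moments of $J$ are finite.
\end{lem}

\begin{proof}
The symbol of $\cL$ is $m(\xi)=\int(1-\cos(\xi\cdot z))K(z)\,dz$. By the L\'evy--Khintchine formula, $e^{-tm}$ is the Fourier transform of an even probability measure $\mu_t$ with second moment $t\int|z|^2K$. Thus $\Pi:=\int_0^\infty\lambda e^{-\lambda t}\mu_t\,dt$ is an even probability measure with finite second moment and Fourier transform $\lambda/(\lambda+m)$. This function is radial if $K$ is radial, and smooth if $K$ has compact support.

If $0\le K_1\le K$ is even and has finite mass $\kappa_1$, then
\[
\mu_t=e^{-t\kappa_1}\sum_{j\ge0}\frac{t^j}{j!}\,K_1^{*j}*\mu_t',
\]
where $\mu'_t$ corresponds to $K-K_1$. The terms with $j\ge1$ are absolutely continuous. Taking $K_1=K$ if $\kappa<\infty$, and letting $\kappa_1\to\infty$ otherwise, we get $\Pi=\beta\delta_0+(1-\beta)J\,dz$ with $J$ a probability density. Now take $K_1=\min\{K,1\}$. Then $K_1*K_1$ is continuous and positive on some $B_r$, so $K_1^{*2j}$ is continuous and positive on $B_{jr}$. For $t\le1$, the measures $\mu_t'$ give mass at least $1/2$ to a fixed ball. Hence $J$ is admissible.

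Let $\varphi\in C_c^\infty$ and $\xi:=\Pi*\varphi\in W^{2,1}\cap H^2$, so that $\xi+\cL\xi/\lambda=\varphi$. By density we may test \eqref{EQ} with $\xi$. This gives $u=\Pi*v$, that is, $J*v=g(v)$. If $u$ is stable, then $\int h'(u)\xi^2\le\int\varphi\xi$. The Cauchy--Schwarz inequality then yields $\int\varphi\xi\le\int\varphi^2/h'(u)$, which is \eqref{STAB} for $v$.
\end{proof}

Since $h'>0$, the map $u\mapsto v$ preserves \eqref{mono}, and $v$ is Lipschitz or one-dimensional exactly when $u$ is. Moreover,
\[
g'(h(t))>0\iff f'(t)<\kappa,\qquad g'(h(t))>1\iff f'(t)<0 .
\]
We denote by $V$ a primitive of $g(s)-s$. If $f=-W'$ and \eqref{W} holds, then $h(\pm1)=\pm1$, and we take
\begin{equation}\label{V}
V(h(t))=\frac{1}{\lambda(1-\beta)}\Big(W(t)-\frac{W'(t)^2}{2\lambda}\Big).
\end{equation}
As $(W')^2/W$ is bounded, $V$ satisfies \eqref{W} when $\lambda$ is large. Conditions \eqref{LIM} and \eqref{flat} are preserved as well.

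From now on, therefore, $u$ is a bounded continuous solution of \eqref{CONV}, with $J$ admissible and $g\in C^1$. We write
\[
p:=\nabla u,\qquad a:=g'(u).
\]
If $u$ is Lipschitz, then $ap=J*p$ a.e.

\begin{lem}\label{Lreg}
{\rm(i)} If \eqref{mono} holds, then $a>0$ and $u$ is stable.

{\rm(ii)} If $g'\ge c>0$ on the range of $u$, then $p$ is bounded and uniformly continuous.
\end{lem}

\begin{proof}
(i) Let $\varphi:=\partial_{x_n}u$. Fatou's lemma for difference quotients gives $a\varphi\ge J*\varphi>0$. To obtain \eqref{STAB}, integrate against $J(x-y)$ the inequality
\[
2\xi(x)\xi(y)\le\xi^2(x)\frac{\varphi(y)}{\varphi(x)}+\xi^2(y)\frac{\varphi(x)}{\varphi(y)} .
\]

(ii) Write
\begin{equation}\label{split}
J=J_1+J_2,\qquad J_1\in C_c^\infty,\qquad\|J_2\|_{L^1}\le c/2 .
\end{equation}
Then $d:=\|u(\cdot+z)-u\|_\infty$ satisfies $cd\le C|z|+cd/2$, so $u$ is Lipschitz. Hence $p=(J*p)/a$ is uniformly continuous.
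\end{proof}

\section{Proof of Theorem \ref{T1}}\label{PF1}

Let $u$ be Lipschitz and stable. Then $a\ge0$ by \eqref{STAB}. We introduce the uniformly continuous function
\begin{equation}\label{delta}
\delta(x):=(J*|p|)(x)-|(J*p)(x)|=\min_{|\omega|=1}\int\big(|p(y)|-p(y)\cdot\omega\big)J(x-y)\,dy\ge0 .
\end{equation}
We have $\delta=J*|p|-a|p|$ a.e. If $\delta$ vanishes at a single point, then $p=|p|\omega$ a.e.\ for some $\omega$, and so $u$ is a nondecreasing function of $x\cdot\omega$.

If $\xi$ is bounded and $\eta$ is Lipschitz with compact support, then \eqref{STAB} applied to $\xi\eta$ can be rewritten as
\begin{equation}\label{CAC}
\int\xi\,(J*\xi-a\xi)\,\eta^2\le\frac12\iint\xi(x)\xi(y)\big(\eta(x)-\eta(y)\big)^2J(x-y)\,dx\,dy .
\end{equation}
A first consequence is a Liouville type result.

\begin{lem}\label{Lio}
Let $u$ be Lipschitz and stable. If $\int_{B_R(x)}|p|^2\le CR^2$ for all $x$ and all $R\ge1$, then $u$ is a nondecreasing function of $x\cdot\omega$ for some unit vector $\omega$.
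\end{lem}

\begin{proof}
Use \eqref{CAC} with $\xi=|p|$ and $\eta=\min\{1,(1-\log|x|/\log R)_+\}$. For $R\ge2$, by symmetry and a dyadic decomposition,
\[
\int|p|\,\delta\,\eta^2\le\frac12\int|z|^2J(z)\int_0^1\!\!\int|p(x-tz)|^2|\nabla\eta(x)|^2\,dx\,dt\,dz\le\frac C{\log R}.
\]
Hence $|p|\delta=0$ a.e. So either $p=0$ a.e., or $\delta$ vanishes somewhere.
\end{proof}

Next we define the energy density and, for $0\le\psi\in C_c^1(\R^n)$, the weighted energy:
\[
H_w(x):=\frac14\int\big(w(x)-w(y)\big)^2J(x-y)\,dy+V(w(x)),\qquad\cE_\psi(w):=\int\psi H_w .
\]

\begin{lem}\label{Lslide}
Let $v$ be a bounded Lipschitz solution of \eqref{CONV} which is nondecreasing in a direction $e$. Let $v^t:=v(\cdot+te)$, and let $v^\pm$ be the limits of $v^t$ as $t\to\pm\infty$. Let $w$ be bounded and measurable with values in the domain of $V$, and set $w_t:=\min\{w,v^t\}$, $\dot w_t:=\partial_tw_t$. Then, for $-\infty\le t_1<t_2\le\infty$,
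\begin{equation}\label{ID}
\begin{split}
\cE_\psi(w_{t_2})&-\cE_\psi(w_{t_1})=\int_{t_1}^{t_2}\!\!\int\psi\,\dot w_t\;J*(v^t-w)_+\,dx\,dt\\
&+\frac12\int_{t_1}^{t_2}\!\!\iint\big(\psi(y)-\psi(x)\big)\big(w_t(x)-w_t(y)\big)\dot w_t(x)J(x-y)\,dx\,dy\,dt .
\end{split}
\end{equation}
In particular,
\begin{gather}
|\cE_\psi(v)-\cE_\psi(v^\pm)|\le C\|\nabla\psi\|_{L^1},\label{S1}\\
V(s)\int\psi\ge\cE_\psi(v^-)-C\|\nabla\psi\|_{L^1}\quad\text{if }s\in\R\text{ and }v^-\le s\le v^+\text{ in }\R^n.\label{S2}
\end{gather}
\end{lem}

\begin{proof}
Differentiate $\cE_\psi(w_t)$, and exchange $x$ and $y$ in the term containing $\dot w_t(y)$. The result is $\int\psi\,\dot w_t\,(g(w_t)-J*w_t)$ plus the integrand in $t$ of the last term of \eqref{ID}. Where $\dot w_t\ne0$ we have $w_t=v^t$, and so
\begin{equation}\label{sign}
g(w_t)-J*w_t=J*(v^t-w_t)=J*(v^t-w)_+ .
\end{equation}
This proves \eqref{ID}. Since $\dot w_t\ge0$ and $\int\dot w_t\,dt\le\operatorname{osc}v$, the last term of \eqref{ID} is at most $C\|\nabla\psi\|_{L^1}\int|z|J$ in absolute value. The choices $w=\sup v$ and $w=s$ give \eqref{S1} and \eqref{S2}.
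\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{T1}]
For $n=2$ the result follows from Lemmas~\ref{Lreg}(i) and~\ref{Lio}. Let $n=3$, $m:=\inf u$ and $M:=\sup u$. The limits $u^\pm$ of $u$ as $x_3\to\pm\infty$ are stable Lipschitz solutions. They solve \eqref{CONV} in $\R^2$ with the admissible kernel $\int J\,dz_3$. They are stable there too, as one sees by testing with $\xi(x')T^{-1/2}\mathbf 1_{[0,T]}(x_3)$ and letting $T\to\infty$. By Lemma~\ref{Lio}, each of them is a monotone, possibly constant, function of one variable. Their limits are the constants $m^+:=\inf u^+$ and $M$ for $u^+$, and $m$ and $M^-:=\sup u^-$ for $u^-$.

Let $\psi$ be a standard cutoff between $B_R(x_0)$ and $B_{2R}(x_0)$, so that $\|\nabla\psi\|_{L^1}\le CR^2$. By \eqref{S1}, the values of $\cE_\psi$ at $u$, $u^\pm$, $m$, $M^-$, $m^+$ and $M$ differ by at most $CR^2$. Letting $R\to\infty$, we see that $V$ takes the same value at the four constants. We normalize this value to be $0$, and then all seven energies are $O(R^2)$.

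Let $s\in[m,M]$. We apply \eqref{S2} to $u^+$ if $s\ge m^+$, to $u^-$ if $s\le M^-$, and to $u$ otherwise. In each case $V(s)\int\psi\ge-CR^2$, and so $V(s)\ge0$. Consequently
\begin{equation}\label{kin}
\int_{B_R(x_0)}\int\big(u(x)-u(y)\big)^2J(x-y)\,dy\,dx\le CR^2\qquad\text{for all }x_0\text{ and }R\ge1 .
\end{equation}

It remains to pass from \eqref{kin} to the gradient. The constants $m$ and $M$ are limits of stable solutions, so they are stable, which means $g'(m),g'(M)\ge1$. Together with Lemma~\ref{Lreg}(i), this gives $g'\ge c>0$ on $[m,M]$. Using \eqref{split} and the lower bound for $J$ on the support of $J_1$, we find
\[
c|p|\le|\nabla J_1*u|+|J_2|*|p|,\qquad|\nabla J_1*u|^2(x)\le C\int\big(u(x)-u(y)\big)^2J(x-y)\,dy .
\]
By Minkowski's inequality and \eqref{kin}, the finite number $S:=\sup_{x_0}\|p\|_{L^2(B_R(x_0))}$ satisfies $cS\le CR+cS/2$. Hence Lemma~\ref{Lio} applies to $u$.
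\end{proof}

\section{Proof of Theorem \ref{T3}}\label{PF3}

In this section and the next, $u$ solves \eqref{CONV} and satisfies \eqref{mono} and \eqref{LIM}, and $V$ satisfies \eqref{W}. By Lemma~\ref{Lreg} and $g'(\pm1)>1$, we have $g'>0$ on $[-1,1]$, $u$ is stable, and $p$ is bounded and uniformly continuous. We extend $g$, and hence $V$, to $\R$ with the same smoothness, so that
\[
g'(s)\ge1+c_1\quad\text{for }|s|\ge\theta,
\]
for some $c_1>0$ and $\theta\in(0,1)$. We set $\Gamma:=\{|u|\le\theta\}$. By \eqref{S1},
\begin{equation}\label{EB}
\int_{B_R(x)}H_u+|\Gamma\cap B_R(x)|\le CR^{n-1}\qquad\text{for all }x\text{ and }R\ge1 .
\end{equation}
Every sequence of translates of $u$ has a subsequence converging in $C^1_{\rm loc}$ to a solution. By \eqref{EB}, \emph{no such limit is a constant in $(-1,1)$}.

For $\nu\in\R^n\setminus\{0\}$ and $q:\R\to\R$, set $J_\nu q(t):=\int q(t+z\cdot\nu)J(z)\,dz$ and
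\begin{equation}\label{Phi}
\begin{gathered}
\cI(\nu,q):=\frac14\iint\big(q(t+z\cdot\nu)-q(t)\big)^2J(z)\,dz\,dt+\int V(q)\,dt,\\
\Phi(\nu):=\inf\{\cI(\nu,q):\ q(\pm\infty)=\pm1\}.
\end{gathered}
\end{equation}
Alberti and Bellettini \cite{AB1} proved that this infimum is attained by a nondecreasing function $q_\nu$. Their result holds for every even, nonnegative, integrable kernel with finite first moment, and every continuous coercive $V\ge0$ vanishing only at $\pm1$. The minimizer solves $J_\nu q_\nu=g(q_\nu)$. Hence it is continuous, it is $C^1$ by Lemma~\ref{Lreg}(ii), and $q_\nu'=J_\nu q_\nu'/g'(q_\nu)>0$.

We begin with a comparison lemma for the localized energy
\[
\cF(w,\Omega):=\frac14\iint_{\Omega\times\Omega}\big(w(x)-w(y)\big)^2J(x-y)\,dx\,dy+\int_\Omega V(w)\le\int_\Omega H_w .
\]

\begin{lem}\label{Lglue}
Let $R_j\to\infty$ and $u(R_j\cdot)\to u_\infty$ in $L^1_{\rm loc}$. Let $0<r<r'$, and let $|w_j|\le1$ satisfy $w_j(R_j\cdot)\to u_\infty$ in $L^1(B_{r'}\setminus B_r)$. Then
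\[
\int_{B_{rR_j}}H_u\le\cF(w_j,B_{r'R_j})+o(R_j^{n-1}).
\]
\end{lem}

\begin{proof}
We first show that $u$ is a minimizer: if $|w|\le1$ and $w=u$ outside a bounded set, then $\int(H_w-H_u)\ge0$. Let $u^t:=u(\cdot+te_n)$. For $t\ge0$, the function $w_t:=\min\{w,u^t\}$ equals $u$ outside the same set. By \eqref{sign},
\[
\frac d{dt}\int(H_{w_t}-H_u)=\int\dot w_t\big(g(w_t)-J*w_t\big)\ge0 .
\]
So, by \eqref{LIM}, the energy of $w$ is at least that of $\min\{w,u\}$. The family $\max\{\min\{w,u\},u^t\}$, $t\le0$, increases from $\min\{w,u\}$ to $u$, and along it the same derivative is nonpositive. This proves minimality.

Write $R=R_j$. For $s\in(r,r')$, compare $u$ with the function equal to $w_j$ in $B_{sR}$ and to $u$ outside. This gives $\int_{B_{sR}}H_u\le\cF(w_j,B_{sR})+Y(s)$, where
\[
Y(s):=\iint_{|x|<sR\le|x+z|}\big(w_j(x)-u(x+z)\big)^2J(z)\,dx\,dz .
\]
By Fubini's theorem and scaling,
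\[
R^{1-n}\int_r^{r'}Y(s)\,ds\le\int|z|J(z)\int_{\{|x|<r',\ |x+z/R|\ge r\}}\big(w_j(Rx)-u(Rx+z)\big)^2dx\,dz .
\]
The inner integral is bounded, and it tends to $0$ for each $z$. Hence $Y(s_j)=o(R^{n-1})$ for suitable $s_j\in(r,r')$.
\end{proof}

The next lemma turns flatness in $L^1$ into smallness of the tilt.

\begin{lem}\label{Ltilt}
If \eqref{flat} holds, then
\begin{equation}\label{tilt}
\int_{B_{R_j}}(|p|-p\cdot e)=o(R_j^{n-1}).
\end{equation}
\end{lem}

\begin{proof}
Let $q:=q_e$ and $T_z(s):=q(q^{-1}(s)+z\cdot e)$. We use \eqref{ID} with $v=q(x\cdot e)$, $t_1=-\infty$, $t_2=\infty$, and substitute $s=v^t(x)$. For every $|w|\le1$ we obtain
\begin{equation}\label{cal}
\cE_\psi(w)=\int\psi X_w+\iint\big(\psi(x+z)-\psi(x)\big)\Psi\big(z,w(x),w(x+z)\big)J(z)\,dx\,dz,
\end{equation}
where
\begin{align*}
X_w(x)&:=\int_{-1}^{w(x)}\!\!\int\big(T_z(s)-w(x+z)\big)_+J(z)\,dz\,ds\ge0,\\
\Psi(z,s_1,s_2)&:=\frac12\int_{-1}^{s_1}\big(s-\min\{T_z(s),s_2\}\big)\,ds .
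\end{align*}
The function $\Psi$ is $1$-Lipschitz in each of $s_1,s_2\in[-1,1]$.

Let $Q_j(x):=q(x\cdot e-t_0R_j)$, which is a constant $\pm1$ if $t_0$ is infinite. Then $X_{Q_j}=0$, and $(u-Q_j)(R_j\cdot)\to0$ in $L^1_{\rm loc}$. Take $\psi=\psi_0(\cdot/R_j)$, with $\psi_0$ radially nonincreasing and equal to $1$ on $B_2$. The last terms in \eqref{cal} for $w=u$ and for $w=Q_j$ differ by at most
\[
2\iint|\psi(x+z)-\psi(x)|\,|u-Q_j|(x)\,J(z)\,dx\,dz=o(R_j^{n-1}).
\]
Indeed, the integral in $x$ is at most $C|z|R_j^{n-1}$, and it is $o(R_j^{n-1})$ for each $z$.

Next, $R_j^{1-n}\int_{B_{rR_j}}H_{Q_j}$ tends to $\Phi(e)\mathcal H^{n-1}(B_r\cap\{x\cdot e=t_0\})$, which is continuous in $r$. So Lemma~\ref{Lglue} gives $\limsup_jR_j^{1-n}\int_{B_{rR_j}}(H_u-H_{Q_j})\le0$ for each $r$. Integrating over the levels of $\psi_0$, with the help of \eqref{EB}, we get $\cE_\psi(u)\le\cE_\psi(Q_j)+o(R_j^{n-1})$. Hence \eqref{cal} yields
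\begin{equation}\label{X}
\int_{B_{2R_j}}X_u=o(R_j^{n-1}).
\end{equation}

Set $N:=|p|-p\cdot e$. For each $\varepsilon>0$, the function $X_u$ has a positive lower bound on $\Gamma\cap\{N\ge\varepsilon\}$. Otherwise, some limit $v$ of translates of $u$ has $|v(0)|\le\theta$, $|\nabla v(0)|-\nabla v(0)\cdot e\ge\varepsilon$ and $X_v(0)=0$. The last condition gives $v(z)\ge T_z(v(0))$ for all $z$, with equality at $z=0$. Then $\nabla v(0)$ is a positive multiple of $e$, a contradiction. By \eqref{X} and \eqref{EB}, it follows that $\int_{\Gamma\cap B_{2R_j}}N=o(R_j^{n-1})$.

Finally, $aN\le J*N$, so $c_1N\le J*N-N+(1+c_1)N\mathbf 1_\Gamma$. We integrate this against a smooth cutoff $\eta$ between $B_{R_j}$ and $B_{2R_j}$. Since $\|J*\eta-\eta\|_{L^1}\le C\|D^2\eta\|_{L^1}\le CR_j^{n-2}$, we obtain \eqref{tilt}.
\end{proof}

As $J$ may be rough, we need a regularized normal field. Fix a smooth probability density $\rho$ supported in a small ball inside $B_1$, so that $U:=\rho*u$ satisfies $|U|\le\theta_1<1$ on $\Gamma$. Fix $\theta_2\in(\theta_1,1)$ and set
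\[
\Gamma':=\{|U|\le\theta_2\},\qquad D(x):=\min_{\overline{B_1(x)}}\delta .
\]

\begin{lem}\label{Lnormal}
There is $c_0>0$ such that $|\nabla U|+D\ge2c_0$ on $\Gamma'$. The Lipschitz field $\nu:=\nabla U/\max\{|\nabla U|,c_0\}$ satisfies $|\nabla\nu|\le C\sqrt D$ a.e.\ on $\Gamma'$. If $x\in\Gamma'$, $p(x)\ne0$ and $\delta(x)<c_0$, then $|\nu|=1$ and $\big|\nu-p/|p|\big|\le C\sqrt\delta$ at $x$.
\end{lem}

\begin{proof}
If the first claim fails, there is a limit $v$ of translates of $u$ with $|\rho*v(0)|\le\theta_2$ and $\rho*\nabla v(0)=0$, for which \eqref{delta} vanishes at some point. Thus $\nabla v=|\nabla v|\omega$ with $\omega$ constant, and $\nabla v$ vanishes somewhere. From $g'(v)|\nabla v|=J*|\nabla v|$ we get $\nabla v\equiv0$. So $v$ is a constant in $(-1,1)$, which is impossible.

Let $|x-y|\le1$, and let $\omega$ attain the minimum in \eqref{delta} at $y$. We have $\big|p-|p|\omega\big|^2=2|p|(|p|-p\cdot\omega)$, and $J$ is bounded below on $B_2$. Hence, with $\mu:=\rho*|p|$,
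\[
|\nabla U-\mu\omega|+|D^2U-\omega\otimes\nabla\mu|\le C\sqrt{\delta(y)}\quad\text{at }x .
\]
If $|\nabla U(x)|>c_0$, this gives $|\nu(x)-\omega|\le C\sqrt{\delta(y)}$. Since $\nabla\nu=({\rm Id}-\nu\otimes\nu)D^2U/|\nabla U|$ there, it also gives $|\nabla\nu(x)|\le C\sqrt{\delta(y)}$. On the rest of $\Gamma'$ we have $D\ge c_0$, and the bound on $\nabla\nu$ is trivial. For the last claim take $y=x$, in which case $\omega=p(x)/|p(x)|$.
\end{proof}

We now come to the main step.

\begin{prop}\label{Piter}
If $n\ge3$ and \eqref{tilt} holds, then $p=|p|e$ in $\R^n$.
\end{prop}

\begin{proof}
Fix $\Lambda\in(1,2]$. Let $R=R_j$ be large, and consider integers $k\ge0$ with $2^k\le\sqrt R$. Set
\begin{gather*}
\lambda_k:=\Lambda-(\Lambda-1)2^{-k},\qquad\tau_k:=A\,4^kR^{-2},\qquad r_k:=(1+2^{-k})R/2,\\
w_k:=(|p|-\lambda_k\,p\cdot e-\tau_k)_+,\qquad b_k:=\int_{B_{r_k}}w_k,\qquad S:=\{w_{k+1}>0\},
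\end{gather*}
where $A$ is a constant chosen in Step 2. Constants may depend on $\Lambda$, but not on $k$ or $R$. We write $X\lesssim Y$ if $X\le C^{k+1}Y$.

On $S$ we have $|p|-\lambda_kp\cdot e\ge(1-\lambda_k/\lambda_{k+1})|p|+\tau_{k+1}/2$. Therefore
\begin{equation}\label{lev}
w_{k+1}+\tau_{k+1}\le3|p|\lesssim w_k\quad\text{on }S .
\end{equation}
Let $\ell:=(r_k-r_{k+1})/8=2^{-k-5}R\ge1$. For $i=1,2,3$, let $\eta_i$ be a smooth cutoff which equals $1$ on $B_{r_{k+1}+(2i-2)\ell}$ and vanishes outside $B_{r_{k+1}+(2i-1)\ell}$, with $\ell|\nabla\eta_i|+\ell^2|D^2\eta_i|\le C$.

\smallskip
\emph{Step 1: a Caccioppoli inequality.} Since $J*p=ap$ and $J*|p|=a|p|+\delta$,
\begin{equation}\label{sub}
J*w_k-aw_k\ge\delta+(a-1)\tau_k\quad\text{on }\{w_k>0\}.
\end{equation}
Apply \eqref{CAC} with $\xi=w_k$ and $\eta=\eta_3$. The integrand on the right vanishes unless $x$ or $y$ lies in $B_{r_k}$, and $w_k\le3\|p\|_\infty$. Hence
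\begin{equation}\label{st1}
\int w_k\,\delta\,\eta_3^2\le(\tau_k+C\ell^{-2})\,b_k\lesssim R^{-2}b_k .
\end{equation}

\emph{Step 2: reduction to the interface.} Let $Mw(x):=\int_{|z|<\ell}(w(x+z)-w(x))J(z)\,dz$. By \eqref{sub} at level $k+1$ and the finiteness of the second moment,
\[
(a-1)(w_{k+1}+\tau_{k+1})\le J*w_{k+1}-w_{k+1}\le Mw_{k+1}+C_0\ell^{-2}\quad\text{on }S,
\]
with $C_0$ independent of $A$. Choose $A:=4^4C_0/c_1$, so that $c_1\tau_{k+1}=C_0\ell^{-2}$. We have $a-1\ge c_1-(1+c_1)\mathbf 1_\Gamma$, and $Mw_{k+1}\ge0$ outside $S$. Thus, by \eqref{lev},
\[
c_1w_{k+1}\le Mw_{k+1}+C|p|\mathbf 1_{\Gamma\cap S}\quad\text{in }\R^n .
\]
We integrate against $\eta_1$. The operator $M$ is symmetric, and $|M\eta_1|\le C\ell^{-2}\mathbf 1_{B_{r_k}}$ because $J$ is even. Using \eqref{lev} again, we get $b_{k+1}\lesssim R^{-2}b_k+\int_{\Gamma\cap S}|p|\eta_1$. For a small constant $\varepsilon\in(0,c_0)$, fixed below, set
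\[
G:=\Gamma\cap S\cap\{\eta_1>0\}\cap\{\delta<\varepsilon4^{-k}\}.
\]
On $S\cap\{\delta\ge\varepsilon4^{-k}\}$ we have $|p|\lesssim w_k\delta$. So \eqref{st1} gives
\begin{equation}\label{st2}
b_{k+1}\lesssim R^{-2}b_k+|G| .
\end{equation}

\emph{Step 3: a superlinear bound for $|G|$.} With $\nu$ as in Lemma~\ref{Lnormal}, let
\[
Z:=\big(|\nu|-\lambda_k\,\nu\cdot e-\tau_k/c_0\big)_+\le3 .
\]
By Jensen's inequality, $c_0Z\le(|\nabla U|-\lambda_k\nabla U\cdot e-\tau_k)_+\le\rho*w_k$. Since $D(x)\le\delta(y)$ for $|x-y|\le1$, we deduce from \eqref{st1} that
\begin{equation}\label{Z}
\int_{\operatorname{supp}\eta_2}Z\le Cb_k,\qquad\int\eta_2ZD\le C\int w_k\,\delta\,\eta_3^2\lesssim R^{-2}b_k .
\end{equation}
On $G$ we have $p\ne0$ and $p\cdot e<|p|/\lambda_{k+1}$. Lemma~\ref{Lnormal} then gives $|\nu|=1$ and
\[
Z\ge1-\lambda_k/\lambda_{k+1}-C\sqrt\varepsilon\,2^{-k}-\tau_k/c_0\ge c\,2^{-k}\quad\text{on }G,
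\]
provided $\varepsilon$ is small and $R$ is large. Here we used $2^k\tau_k\le AR^{-1/2}$.

The set $G$ is covered by the $2n$ sets $G_\omega:=G\cap\{\nu\cdot\omega\ge n^{-1/2}\}$, where $\omega\in\{\pm e_1,\dots,\pm e_n\}$. Fix $\omega$, and write $x=y+t\omega$ with $y\in\omega^\perp$. Let $\chi\ge0$ be smooth, equal to $1$ on $[-\theta_1,\theta_1]$ and supported in $[-\theta_2,\theta_2]$. Define
\[
\zeta:=\chi(U)\,\eta_2\,Z^2\,(\nu\cdot\omega)_+,\qquad F(y):=\int_\R\zeta\,\partial_tU\,dt .
\]
An integration by parts in $t$ gives $\nabla_yF=\int(\partial_tU\,\nabla_y\zeta-\partial_t\zeta\,\nabla_yU)\,dt$. In this expression the terms containing $\chi'(U)$ cancel. By Lemma~\ref{Lnormal}, the Cauchy--Schwarz inequality and \eqref{Z},
\[
\int|\nabla F|\,dy\le C\int\big(|\nabla\eta_2|Z+\eta_2Z\sqrt D\big)\,dx\lesssim b_k/R .
\]
The function $\zeta\,\partial_tU$ is nonnegative and Lipschitz, uniformly in $k$ and $R$, and it is at least $c\,4^{-k}$ on $G_\omega$. Therefore $|G_\omega|\lesssim\int_{\pi(G_\omega)}F$, where $\pi$ is the projection onto $\omega^\perp$, and $F\ge c\,16^{-k}$ on $\pi(G_\omega)$. With $\gamma:=\frac{n-1}{n-2}$, the Sobolev inequality in $\R^{n-1}$ yields
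\begin{equation}\label{st3}
|G_\omega|\lesssim\int F^\gamma\,dy\le C\Big(\int|\nabla F|\,dy\Big)^\gamma\lesssim(b_k/R)^\gamma .
\end{equation}

\emph{Step 4: iteration.} Let $\alpha_k:=R^{1-n}b_k$. By \eqref{st2} and \eqref{st3}, $\alpha_{k+1}\lesssim R^{-2}\alpha_k+\alpha_k^\gamma$. In particular, for some $C\ge1$,
\[
\alpha_{k+1}\le C^{k+1}\alpha_k^{1+1/n}\qquad\text{whenever }R^{-n}\le\alpha_k\le1 .
\]
By \eqref{tilt}, for large $j$ we have $-\log\alpha_0\ge1+\log C\sum_{i\ge1}i(1+1/n)^{-i}$. By induction, $\alpha_k\le\exp(-(1+1/n)^k)$ up to the first index $k=k_j$ with $\alpha_k<R^{-n}$. This index is thus reached in $O(\log\log R)$ steps, within the range $2^k\le\sqrt R$. Hence
\[
\int_{B_{R_j/2}}\big(|p|-\lambda_{k_j}p\cdot e-A/R_j\big)_+\le1/R_j .
\]
Since $1\le\lambda_{k_j}\le\Lambda$, letting $j\to\infty$ gives $|p|\le\Lambda\,p\cdot e$ in $\R^n$. It remains to let $\Lambda\to1$.
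\end{proof}

Theorem~\ref{T3} follows from Lemma~\ref{Ltilt} and Proposition~\ref{Piter}.

\section{Proof of Theorem \ref{T2}}\label{PF2}

We have to check \eqref{flat}. Let $P_\Phi(E,B):=\int_{B\cap\partial^*E}\Phi(\nu_E)\,d\mathcal H^{n-1}$, with $\Phi$ as in \eqref{Phi}. We use the following theorem of Alberti and Bellettini \cite{AB1,AB2}. It holds for even $0\le J\in L^1$ with finite first moment, and for continuous $V\ge0$ which vanishes only at $\pm1$ and grows at least linearly.

\smallskip
\emph{Let $B$ be a ball. As $R\to\infty$, the functionals $w\mapsto R^{1-n}\cF(w(\cdot/R),RB)$ $\Gamma$-converge in $L^1(B)$. The limit is $P_\Phi(E,B)$ if $w=\mathbf 1_E-\mathbf 1_{E^c}$ with $E$ of finite perimeter in $B$, and $+\infty$ otherwise. Sequences along which the functionals are bounded are relatively compact in $L^1(B)$.}

\begin{lem}\label{Lblow}
There are $R_j\to\infty$ and a set $E$ such that $u(R_j\cdot)\to\mathbf 1_E-\mathbf 1_{E^c}$ in $L^1_{\rm loc}$. The set $E$ minimizes $P_\Phi$ under compact perturbations, and $\mathbf 1_E$ is nondecreasing in $x_n$.
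\end{lem}

\begin{proof}
Convergence follows from \eqref{EB}, and monotonicity from \eqref{mono}. Let $E'\triangle E\Subset B_r$, where $\partial B_r$ carries no perimeter of $E$, and let $r'>r$. Apply Lemma~\ref{Lglue} to a recovery sequence for $E'$ in $B_{r'}$, truncated to $[-1,1]$. With the $\Gamma$-liminf inequality, this gives $P_\Phi(E,B_r)\le P_\Phi(E',B_{r'})$. Now let $r'\to r$.
\end{proof}

The function $\Phi$ is positive, even and $1$-homogeneous. For part (b) we need to know that it is also regular and elliptic.

\begin{lem}\label{LPhi}
Assume that $g$ is smooth and that all moments of $J$ are finite. Then $\Phi\in C^5(\R^n\setminus\{0\})$, and $D^2\Phi(\nu)[\tau,\tau]>0$ whenever $\tau\ne0$ is orthogonal to $\nu$.
\end{lem}

\begin{proof}
The operator $J_\nu$ is the convolution with a positive probability density on $\R$.

\smallskip
\emph{Step 1: uniqueness and nondegeneracy.} Let $d$ be bounded and continuous, with $\liminf_{t\to\pm\infty}d\ge0$. Suppose that $J_\nu d=bd$, where $b>1$ on $\{d<0\}$. Then $d$ has no negative minimum. So $d\ge0$, and $d\equiv0$ if $d$ vanishes at some point.

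Let $w$ be a continuous solution of $J_\nu w=g(w)$ with $w(\pm\infty)=\pm1$. Taking $d=1\pm w$, we see that $|w|<1$. Choose $T$ with $w\le-\theta$ on $(-\infty,-T]$ and $w\ge\theta$ on $[T,\infty)$, and translate $q_\nu$ so that $\min_{[-T,T]}(q_\nu-w)=0$. Where $q_\nu<w$, both values lie in the same component of $\{|s|\ge\theta\}$. Taking $d=q_\nu-w$, we get $w=q_\nu$.

Similarly, let $\varphi\in H^1(\R)$ solve $J_\nu\varphi=g'(q_\nu)\varphi$. Choose $\sigma\in\R$ so that the minimum of $d:=\sigma q_\nu'-\varphi$ on $\{|q_\nu|\le\theta\}$ is $0$. Then $\varphi=\sigma q_\nu'$.

\smallskip
\emph{Step 2: regularity.} Fix $\nu_0$, and let $q:=q_{\nu_0}$, $b:=g'(q)$ and $\mathcal A:=b-J_{\nu_0}$. We apply the splitting \eqref{split} to difference quotients of successive derivatives. This shows that all derivatives of $q$ are bounded, and that $\varphi\in L^2$ and $\mathcal A\varphi\in H^k$ imply $\varphi\in H^k$. As $q'\in L^1$, interpolation gives $q'\in H^k$ for all $k$. With $\tilde b:=\max\{b,1+c_1\}$, write
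\[
\mathcal A=b\,(1-\tilde b^{-1}J_{\nu_0})-(1-b/\tilde b)J_{\nu_0}.
\]
On $L^2$ the first term is invertible. The second is compact, because $1-b/\tilde b$ has compact support. So $\mathcal A$ is self-adjoint and Fredholm, with kernel $\R q'$ by Step 1. It follows that $(\varphi,\sigma)\mapsto\mathcal A\varphi-\sigma q'$ is an isomorphism from $\{\varphi\in H^k:\int\varphi q'=0\}\times\R$ onto $H^k$, for every $k$.

The operator $J_\nu$ is the Fourier multiplier $s\mapsto\widehat J(s\nu)$, and all derivatives of $\widehat J$ are continuous and vanish at infinity. Hence, for $j\ge0$, the map $\nu\mapsto J_\nu$ is $C^j$ in the norm of operators from $H^{k+j}$ to $H^k$. The implicit function theorem gives, for $\nu$ near $\nu_0$, a solution $(\varphi_\nu,\sigma_\nu)\in H^{12}\times\R$ of
\[
g(q+\varphi)-J_\nu(q+\varphi)=\sigma q',\qquad\int\varphi q'=0,
\]
which is continuous in $\nu$ and vanishes at $\nu_0$. Take successive difference quotients in $\nu$ and invert the linearized operator each time. This shows that $\nu\mapsto\varphi_\nu$ is $C^j$ with values in $H^{12-j}$ for $j\le5$.

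The function $w:=q+\varphi_\nu$ satisfies $\int(g(w)-J_\nu w)w'=V(1)-V(-1)=0$, because $J$ is even. Hence $\sigma_\nu=0$, and $w$ is a translate of $q_\nu$ by Step 1. Thus $\Phi(\nu)=\cI(\nu,q+\varphi_\nu)$ is $C^5$ near $\nu_0$.

\smallskip
\emph{Step 3: ellipticity.} Let $\dot q$ be the derivative of $\varphi_\nu$ at $\nu_0$ in the direction $\tau$, and write $t':=t+z\cdot\nu_0$. We differentiate $\cI(\nu,q+\varphi_\nu)$ twice, use the equation for $q$, and integrate by parts in $t$. This gives $D^2\Phi(\nu_0)[\tau,\tau]=\mathcal Q(\dot q)$, where
\[
\mathcal Q(\varphi):=\iint\Big(\frac12(z\cdot\tau)^2q'(t)-2(z\cdot\tau)\varphi(t)\Big)q'(t')J(z)\,dz\,dt+\int\varphi\,\mathcal A\varphi .
\]
If $\psi$ is bounded with compact support, then $\mathcal Aq'=0$ and the symmetry $(t,z)\mapsto(t',-z)$ give
\[
\mathcal Q(q'\psi)=\frac12\iint\big(z\cdot\tau+\psi(t')-\psi(t)\big)^2q'(t)q'(t')J(z)\,dz\,dt .
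\]
The functional $\mathcal Q$ is continuous on $L^2$. By truncation and Fatou's lemma, $\mathcal Q(\dot q)$ is at least the last expression with $\psi=\dot q/q'$. This is positive, since $J>0$ and $z\cdot\tau$ does not agree a.e.\ with a function of $z\cdot\nu_0$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{T2}]
Since $u$ is Lipschitz, Theorem~\ref{T1} covers $n\le3$. For $n\ge4$, by Theorem~\ref{T3}, it suffices to show that the set $E$ of Lemma~\ref{Lblow} is a half-space, unless it is $\emptyset$ or $\R^n$.

\smallskip
(a) Here $J$ is radial, so $P_\Phi$ is a multiple of the perimeter, and the claim is classical. We recall the argument, referring to \cite{G} for the regularity theory. A tangent cone to $E$ at infinity is minimizing and monotone in $x_n$. Since $n\le8$, its boundary is smooth outside the origin. Its link $\Sigma$ is a compact minimal hypersurface of the sphere, and is therefore connected. On $\Sigma$, the component $\nu_n\ge0$ of the inner normal solves $\Delta_\Sigma\nu_n+|{\rm II}|^2\nu_n=0$. By the strong maximum principle, either $\nu_n>0$ or $\nu_n\equiv0$. In the first case, integration gives ${\rm II}=0$. In the second, the cone is invariant under vertical translations, so it is smooth at the origin too. In both cases the cone is a half-space, and by the monotonicity formula so is $E$.

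\smallskip
(b) Chen, Lan and Liu \cite{CLL} proved the following extension of Simon's anisotropic Bernstein theorem. \emph{Let $\Phi\in C^{4,\alpha}(\R^4\setminus\{0\})$ be positive, even and $1$-homogeneous, with $D^2\Phi(\nu)$ positive definite on $\nu^\perp$. Then every nontrivial generalized subgraph which globally minimizes $P_\Phi$ in $\R^4$ is a half-space.} By Lemmas~\ref{Lred}, \ref{Lblow} and~\ref{LPhi}, this applies to $\R^4\setminus E$.

\smallskip
Finally, let $n\ge9$. Del Pino, Kowalczyk and Wei \cite{DKW} constructed a solution $u_0$ of $-\Delta u_0=u_0-u_0^3$ which satisfies \eqref{mono} and \eqref{LIM} and is not one-dimensional. Let $K$ be the kernel of $3(3-\Delta)^{-1}$. It is a radial probability density with exponential decay, so \eqref{K} holds. The map $h(t):=t+(t-t^3)/3$ is a smooth increasing diffeomorphism of $[-1,1]$, and $v:=h(u_0)$ satisfies $K*v=u_0$. Hence $\cL v=v-u_0=-W'(v)$, where
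\[
W(h(t)):=\frac{(1-t^2)^2(3-2t^2)}{36}.
\]
This $W$ is smooth and satisfies \eqref{W}. The solution $v$ satisfies \eqref{mono} and \eqref{LIM}, and it is not one-dimensional.
\end{proof}

\end{document}
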